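\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Poinc}{Poinc}
\DeclareMathOperator{\Vac}{Vac}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\iHom}{\mathcal{H}om}
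\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\bW}{\mathbf W}
\newcommand{\sV}{\mathsf V}
\newcommand{\src}{\mathsf s}
\newcommand{\tgt}{\mathsf t}
\newcommand{\cok}{\mathsf q}
\newcommand{\fm}{\mathfrak m}

\title{Global Rankin--Selberg duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $M\le N$ and every smooth projective complex curve, we prove that the geometric Langlands equivalence for $\GL_M\times\GL_N$ takes the Rankin--Selberg period sheaf to the $L$-sheaf of the tensor product representation. This is the global conjecture of Ben-Zvi, Sakellaridis and Venkatesh for the dual pair whose local conjecture is the untwisted Gaiotto equivalence of Travkin and Yang. The identification holds on the whole stack of local systems, including the reducible ones and those at which the $L$-function has a pole.
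\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Let $C$ be a smooth connected projective curve of genus $g$ over $k=\mathbb C$, with canonical bundle $\Omega$. Put $\mathbf O=k[\![t]\!]$ and $\mathbf F=k(\!(t)\!)$. For a coherent sheaf $E$ on $C$ of generic rank $n$, set
\[
|E|=\deg E-n(n-1)(g-1),\qquad \kappa_n=(g-1)\sum_{i=0}^{n-1}i^2 .
\]
A superscript $d$ on a moduli stack singles out the locus $|E|=d$.

For a stack $Y$, let $D(Y)$ be the DG category of D-modules and $\Shv(Y)$ its subcategory of ind-holonomic objects. A \emph{sheaf} is a locally bounded holonomic complex. The constant sheaf $k_Y$ and the exponential D-module are normalized so that $k_{\mathbb A^1}[1]$ and $\exp[1]$ are perverse. The notation $D^{\ge m}$ refers to the perverse $t$-structure.

Fix $0\le M\le N$. Put $G=\GL_M\times\GL_N$ and $\kappa=\kappa_N-\kappa_M$. Let $\Loc$ be the derived stack of pairs $(\sigma_M,\sigma_N)$ of de Rham local systems on $C$ of ranks $M$ and $N$.

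\subsection{Reminder on the untwisted Gaiotto equivalence}
Travkin and Yang \cite{TY} describe the D-modules on the affine Grassmannian of $\GL_N$ that are equivariant for $\GL_M(\mathbf O)\ltimes U_{M,N}(\mathbf F)$ against a character. The answer is the category of equivariant coherent complexes on a shearing of $T^*(k^M\otimes k^N)$. This is the local conjecture of \cite{BZSV} for the Rankin--Selberg period. Their proof descends from the case $M=N$, treated in \cite{BFGT}. We will use that case in the following form.

Let $\cS$ be the mirabolic Satake category of rank $N$, in its version defined by $*$-pullbacks. Its objects are sheaves on the stack of triples $(L_1,L_2,v)$ modulo $\GL_N(\mathbf F)$, where $L_1,L_2\subset\mathbf F^N$ are lattices and $v\in\mathbf F^N$. The category $\Rep(\GL_N\times\GL_N)$ acts on $\cS$. We let the standard representation $V$ of the $i$-th factor act by enlarging $L_i$ by length one. Put $\sV=V\boxtimes V$, and let $\delta$ be the constant sheaf on $\{L_1=L_2\ni v\}$.

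\begin{thm}[{\cite[Theorem 3.6.1]{BFGT}, \cite[\S3]{FGT}}]\label{local}\leavevmode
\begin{enumerate}
\item[(a)] The deequivariantized Ext algebra $\mathfrak A$ of $\delta$, defined by $\Ext^\bullet(\delta,U*\delta)=(U\otimes\mathfrak A)^{\GL_N\times\GL_N}$, is $\Sym(\sV^*)\otimes\Sym(\sV[-2])$.
\item[(b)] Up to shift, the irreducible perverse sheaves in $\cS$ are the objects $(V_\alpha\boxtimes V_\beta)*\delta$, for signatures $\alpha,\beta$. Such an object is supported on $\{v\in L_1\}$ if and only if $\alpha$ is a partition.
\end{enumerate}
\end{thm}

\subsection{Period sheaf and $L$-sheaf}
Let $\cY_{M,N}$ be the stack classifying the following data:
\begin{itemize}
\item a vector bundle $E$ of rank $N$;
\item subbundles $0=F_0\subset F_1\subset\dots\subset F_{N-M}\subset E$, with isomorphisms $F_i/F_{i-1}\simeq\Omega^{N-i}$;
\item a map $v\colon\Omega^{M-1}\to E/F_{N-M}$, which may vanish.
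\end{itemize}
Let $\pi\colon\cY_{M,N}\to\Bun_G$ send these data to $(E/F_{N-M},E)$. The extensions $F_{i+1}/F_{i-1}$ have classes in $H^1(C,\Omega)=k$. If $M<N$, so does the pullback along $v$ of the extension $E/F_{N-M-1}$. Let $\psi\colon\cY_{M,N}\to\mathbb A^1$ be the sum of all these classes. The \emph{period sheaf} has components
\[
P^d=P^d_{M,N}=\pi_!\bigl(\psi^*\exp|_{\cY^d_{M,N}}\bigr)[(N-M+1)d-\kappa],\qquad d\in\mathbb Z .
\]
The shift is the expected dimension of $\cY^d_{M,N}$.

For $M=N$ this is the mirabolic Eisenstein series placed on the diagonal. For $0<M<N$, integration over $v$ splits the last extension, and we get the period for $\GL_M\ltimes U_{M,N}$, in the form $(r,s)=(N-M-1,0)$ of \cite[\S5.1]{TY}. For $M=0$ only $d=0$ occurs, and $\Poinc_N:=P^0_{0,N}$ is the Whittaker sheaf.

Let $\cZ$ be the derived stack of triples $(\sigma_M,\sigma_N,\phi)$, where $\phi$ is a horizontal section of $\sigma_M\otimes\sigma_N$. The \emph{$L$-sheaf} is the direct image of its dualizing complex,
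\[
L=(\cZ\to\Loc)_*\,\omega_\cZ=\bigoplus_{d\in\mathbb Z}L^d\ \in\IndCoh(\Loc).
\]
The grading comes from scaling $\phi$, with linear functions of $\phi$ in weight $-1$. Let $\Psi$ be the right adjoint of the embedding $\IndCoh_\Nilp(\Loc)\subset\IndCoh(\Loc)$ of \cite{AG}.

\subsection{Reminder on the geometric Langlands equivalence}

\begin{thm}[\cite{GLC}]\label{glc}
The Hecke action on $D(\Bun_G)$ extends to an action of $\QCoh(\Loc)$. There is a $\QCoh(\Loc)$-linear equivalence
\[
\LL\colon D(\Bun_G)\xrightarrow{\ \sim\ }\IndCoh_\Nilp(\Loc),\qquad \LL(\Poinc_M\boxtimes\Poinc_N)\simeq\omega_{\Loc}.
\]
\end{thm}

The first sentence means that the Hecke functors over $C^I$, integrated against a D-module on $C^I$, act as the de Rham cohomology of the corresponding tautological bundles. This is compatible with composition and with maps of finite sets $I$.

Our $\LL$ is the functor of \cite{GLC} composed with translation by $\Omega^{(1-n)/2}$ on each $\Bun_n$, and with a twist by a shift of the invertible object $\omega_{\Loc}$. We let an upper modification of length one correspond to $\sigma_n$. In the opposite convention, one also dualizes the local systems.

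\subsection{Global conjecture for $\GL_M\times\GL_N$}
Our main result is the following.

\begin{thm}\label{main}
For all $M\le N$ and $d\in\mathbb Z$, there is an isomorphism in $\IndCoh_\Nilp(\Loc)$
\[
\LL(P^d_{M,N})\simeq\Psi(L^d)[d].
\]
\end{thm}

This is the de Rham form of \cite[Conjecture 12.1.1]{BZSV} for the Rankin--Selberg dual pair. The shift $[d]$ is the shearing of that conjecture. Its normalizing twists are absorbed in our choice of powers of $\Omega$.

On the open substack where $\sigma_M\otimes\sigma_N$ has cohomology only in degree one, the theorem says that
\[
\LL(P^d)\simeq\Lambda^dH^1(C,\sigma_M\otimes\sigma_N)\otimes\omega_{\Loc}.
\]
This is the geometric Rankin--Selberg formula. Formulas of this kind for cuspidal eigensheaves are due to Lysenko \cite{Lys}, and were refined by Liu and Wang \cite{LW} for $\GL_{N-1}\times\GL_N$. Chen and Wang \cite{CW} prove a version of the conjecture for the orthogonal Gross--Prasad period over the neutral component of the irreducible locus.

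Much less was known on the whole of $\Loc$, where Eisenstein series and poles of the $L$-function contribute. Feng and Wang \cite{FW} prove the conjecture for Tate's period of $\GL_1$. For the Hecke period of $\GL_2$ and a singular variant of the period of $\GL_2\times\GL_2$, they match the graded pieces of two-step filtrations and leave the extension problem open. To our knowledge, Theorem \ref{main} is new whenever $M\ge1$ and $N\ge2$.

\subsection{Strategy of the proof}
The $L$-sheaf is a module over the algebra $R$ of functions on $\cZ$. We identify the period as an $R$-module, so that extension classes never have to be compared. There are three steps.

In \S\ref{coh} we characterize the $R$-module $\Psi(L)$. It is complete along the zero section of $\cZ$, and its Koszul complex is $\omega_{\Loc}$. Passing to the Koszul complex categorifies division by the $L$-function.

In \S\ref{dmod} we obtain $P_{M,N}$ from the diagonal kernel of rank $N$ by Fourier transforms. We bound its Hecke translates, which gives completeness. We also show, by descending induction on the rank, that a sheaf killed by all lowering Hecke operators is a multiple of the Whittaker sheaf.

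In \S\ref{comp} we construct the action of $R$ on the period. Theorem \ref{local} implies that the Koszul complex is killed by all lowering operators, and this finishes the proof.

Several ideas come from earlier work. The Fourier transforms are those of Laumon \cite{Lau} and Frenkel--Gaitsgory--Vilonen \cite{FGV}, and the descending induction is modelled on \cite{TY}. An action of $R$ is predicted by the $L$-observables of \cite{BZSV}; see \cite{LW} for a related construction. Local cohomology along the zero section of $\cZ$ was used in \cite{FW}.

For $M=0$, Theorem \ref{main} is part of Theorem \ref{glc}. From now on $M\ge1$, and $x$ denotes a point of $C$.

\section{Coherent side}\label{coh}

\subsection{Two symmetric algebras}
Let $H$ be the perfect complex $R\Gamma_{\mathrm{dR}}(C,\sigma_M\otimes\sigma_N)$ on $\Loc$. Let $H_x$ be the fibre of $\sigma_M\otimes\sigma_N$ at $x$, a vector bundle of rank $MN$. Put
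\[
R=\Sym(H^\vee),\qquad R_x=\Sym(H_x^\vee),
\]
with generators of weight $-1$. Then $\cZ$ is the relative spectrum of $R$, and evaluation at $x$ gives a map $R_x\to R$. Let $\fm\subset R_x$ be the augmentation ideal.

Let $\mathcal D$ be a cocomplete DG category with an action of $\QCoh(\Loc)$. A module will mean a graded module $K=(K^d)_{d\in\mathbb Z}$ in $\mathcal D$. Put
\[
\Prim(K)=\iHom_R(\cO,K),\qquad \Prim_x(K)=\iHom_{R_x}(\cO,K).
\]
Note that $\Prim(K)=\iHom_{R\otimes_{R_x}\cO}(\cO,\Prim_xK)$.

\subsection{Complete modules}
We use the formalism of \cite{DG}. An $R_x$-module $K$ is \emph{local} if $\Prim_xK=0$. It is \emph{complete} if $\RHom_{R_x}(K',K)=0$ for every local $K'$. Put
\[
\Gamma K=\colim_n\iHom_{R_x}(R_x/\fm^n,K).
\]
This is local cohomology along the zero section, and the cone of $\Gamma K\to K$ is local. If $K$ is an $R$-module, so is $\Gamma K$.

\begin{lem}\label{complete}
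If $\lim_n\fm^n\otimes_{R_x}K=0$, then $K$ is complete.
\end{lem}
\begin{proof}
The module $R_x/\fm^n$ is perfect, and is a finite extension of twists of $\cO$ by vector bundles. So for local $K'$,
\[
\RHom(K',R_x/\fm^n\otimes_{R_x}K)=\RHom(\iHom_{R_x}(R_x/\fm^n,K'),K)=0 .
\]
By assumption $K=\lim_nR_x/\fm^n\otimes_{R_x}K$.
\end{proof}

\subsection{A characterization by primitives}

\begin{defn}\label{type}
Let $A\in\mathcal D$. An $R$-module $K$ has \emph{type $A$} if
\begin{enumerate}
\item[(i)] $K$ is complete over $R_x$;
\item[(ii)] $\Prim_x(K)$ vanishes in negative weights;
\item[(iii)] $\Prim(K)$ is $A$, placed in weight $0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{recog}
Two modules of the same type are isomorphic over $R_x$. In particular, their graded components are isomorphic.
\end{prop}
\begin{proof}
Let $K$ have type $A$. The module $\iHom_{R_x}(R_x/\fm^n,K)$ is a finite extension of the objects $\Sym^i(H_x)\otimes\Prim_xK$ with $i\ge0$. So $\Gamma K$ vanishes in negative weights, by (ii). Since $\Prim$ kills local modules, $\Prim(\Gamma K)=\Prim(K)$.

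If an $R$-module vanishes in weights below $e$, its component of weight $e$ equals that of its primitives. Hence $(\Gamma K)^0=A$. The projection to weight $0$ is adjoint to an $R$-linear map
\[
\Gamma K\longrightarrow\iHom_\cO(R,A).
\]
By (iii), this map is an isomorphism on primitives. Its cone vanishes in negative weights and has no primitives, so it is zero by induction on the weight.

If $K_1$ also has type $A$, we get $\Gamma K\simeq\Gamma K_1$. As $K_1$ is complete, the map $\Gamma K\to K_1$ extends to $K\to K_1$. The cone of this extension is both local and complete, so it is zero.
\end{proof}

\subsection{The $L$-sheaf}

\begin{prop}\label{Ltype}
The $R$-module $\Psi(L)$ in $\IndCoh_\Nilp(\Loc)$ has type $\omega_{\Loc}$.
\end{prop}
\begin{proof}
We first work in $\IndCoh(\Loc)$. The direct image of the dualizing complex of the total space of $H_x$ is the bounded below $R_x$-module
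\[
\Xi=R_x\otimes\det(H_x^\vee)\otimes\omega_{\Loc}[MN].
\]
The Koszul resolution gives $\Prim_x\Xi=\omega_{\Loc}$, in weight $0$. In any fixed weight, $\fm^n\otimes_{R_x}\Xi$ vanishes for large $n$. So $\Xi$ is complete, by Lemma \ref{complete}.

A horizontal section is determined by its value at $x$. Therefore $\cZ$ is a closed substack of the total space of $H_x$, and duality for this embedding gives
\[
L=\iHom_{R_x}(R,\Xi).
\]
If $K'$ is local, so is $K'\otimes_{R_x}R$. Hence $L$ is complete. Moreover,
\[
\Prim_xL=\iHom_\cO(R\otimes_{R_x}\cO,\omega_{\Loc}),\qquad \Prim L=\Prim_x\Xi=\omega_{\Loc}.
\]
The first object vanishes in negative weights. So $L$ has type $\omega_{\Loc}$.

Both $\Psi$ and its left adjoint are $\QCoh(\Loc)$-linear. So $\Psi$ commutes with primitives and preserves completeness. Finally, $\Loc$ is quasi-smooth, so $\omega_{\Loc}$ is perfect and $\Psi(\omega_{\Loc})=\omega_{\Loc}$.
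\end{proof}

\section{D-module side}\label{dmod}

\subsection{Action of the Hall category}\label{hall}
Let $\cT$ be the stack of torsion sheaves on $C$. A \emph{modification} of a coherent sheaf is an injection $E\hookrightarrow E'$ with torsion cokernel. It is \emph{elementary} if the cokernel has length one.

Each stack $Y$ below parametrizes a coherent sheaf with additional data. It comes with a stack $Y_1$ of modifications preserving these data, with source and target maps $\src,\tgt\colon Y_1\to Y$ and a cokernel map $\cok\colon Y_1\to\cT$. Modifications can be composed, and the factorizations of a modification correspond to the subsheaves of its cokernel. So $Y$ is a module over $\cT$ in the category of correspondences \cite{GR}. Thus the Hall category $\Shv(\cT)$ acts on $\Shv(Y)$ by
\[
a*F=\tgt_!(\src^*F\otimes\cok^*a).
\]

Let $f\colon Y\to Y'$ take modifications to modifications with the same cokernel. We call $f$ \emph{covariant} if $Y_1=Y\times_{Y',\src}Y_1'$, and \emph{contravariant} if $Y_1=Y\times_{Y',\tgt}Y_1'$. In these two cases $f$, respectively its transpose, is a morphism of modules in correspondences. Therefore:
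\begin{itemize}
\item $f_!$ is $\Shv(\cT)$-linear if $f$ is covariant;
\item $f^*$ is linear if $f$ is contravariant;
\item tensoring with $\chi^*\exp$ is linear if the function $\chi$ is invariant under modifications.
\end{itemize}
All of this holds with a stack $S$ of parameters. It also holds for products $Y\times Y'$, on which $\Shv(\cT\times\cT)$ acts.

\subsection{Fourier transform}
Let $\Sigma$ be either $\{x\}$ or $C$. Let $B_n^\Sigma$ be the stack of pairs $(E,v)$, where $E$ is a coherent sheaf of generic rank $n$, locally free along $\Sigma$, and $v\colon\Omega^{n-1}\to E$. A modification is $(E,v)\to(E',v)$ with $E\subset E'$. We write $B_n=B_n^C$, so that $B_0$ is a point. The projection $p_n\colon B_n\to\Bun_n$ is affine and covariant.

For $n\ge1$, let $j\colon B_n^{\Sigma,\circ}\to B_n^\Sigma$ be the open substack on which $v$ has no zeros along $\Sigma$. The map $j$ is contravariant. Put $\bar E=E/v(\Omega^{n-1})$, so that $|\bar E|=|E|$. Then $B_n^{\Sigma,\circ}$ is the stack of sheaves $\bar E$ together with an extension $e$ of $\bar E$ by $\Omega^{n-1}$.

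Let $Z$ be the stack of triples $(\bar E,e,\bar v)$ with $\bar v\colon\Omega^{n-2}\to\bar E$. It has projections $p$ to $B_{n-1}^\Sigma$ and $q$ to $B_n^{\Sigma,\circ}$, and a function $\langle e,\bar v\rangle\in H^1(C,\Omega)=k$. Define
\[
\Phi(F)=q_!\bigl(p^*F\otimes(-\langle e,\bar v\rangle)^*\exp\bigr).
\]

\begin{lem}\label{fourier}
The functor $\Phi\colon\Shv(B^\Sigma_{n-1})\to\Shv(B_n^{\Sigma,\circ})$ is a linear equivalence. On the component $|\bar E|=d$, put $m=d-(n-1)^2(g-1)$. Then $\Phi[m]$ is $t$-exact, and
\[
\Phi^{-1}(F)=p_!\bigl(q^*F\otimes\langle e,\bar v\rangle^*\exp\bigr)[2m].
\]
\end{lem}
\begin{proof}
A modification in $Z$ is an inclusion $\bar E\subset\bar E'$ such that $\bar v$ lands in $\bar E$ and $e$ is the restriction of $e'$. Then $p$ is contravariant, $q$ is covariant, and the pairing is invariant. So $\Phi$ is linear.

The remaining claims are local on the stack of sheaves $\bar E$. Represent $\RHom(\Omega^{n-2},\bar E)$ by a complex of vector bundles $\mathcal V^0\to\mathcal V^1$. Its Euler characteristic is $m$, by Riemann--Roch. Then $B_{n-1}^\Sigma$ is the kernel of the differential, and Serre duality identifies $B_n^{\Sigma,\circ}$ with the stack $\mathcal V^{0*}/\mathcal V^{1*}$. The usual Fourier transform on $\mathcal V^0$ exchanges sheaves supported on the kernel with $\mathcal V^{1*}$-equivariant sheaves. The claims follow from its exactness and its inversion formula.
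\end{proof}

Put
\[
W_n=\Phi^{-1}\circ j^*,\qquad I_n=j_!\circ\Phi .
\]
The functor $W_n$ is linear, and $W_nI_n\simeq\mathrm{id}$.

\subsection{The period as an iterated Fourier transform}
Let $\cK^d$ be the $!$-direct image of the constant sheaf under the map
\[
B_N^d\to B_N\times\Bun_N,\qquad (E,v)\mapsto((E,v),E).
\]
Consider the linear functor, acting in the first variable,
\[
\bW=p_{M!}\,W_{M+1}\cdots W_N\colon\Shv(B_N\times\Bun_N)\to\Shv(\Bun_G).
\]
Each $W_n$ requires the current section to define a subbundle, and then introduces a section of the quotient. By base change and Lemma \ref{fourier}, $\bW\cK^d$ is the direct image of $\psi^*\exp$ from $\cY^d_{M,N}$, shifted by $[2(N-M)d-2\kappa]$. Thus
\begin{equation}\label{WK}
\bW\cK^d\simeq P^d[(N-M-1)d-\kappa].
\end{equation}

Put $\Vac_n=I_n\cdots I_1(k)\in\Shv(B_n^0)$. The same computation gives
\begin{equation}\label{vac}
W_1\cdots W_N\cK^0\simeq\Poinc_N[-\kappa_N],\qquad p_{n!}\Vac_n\simeq\Poinc_n[\kappa_n].
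\end{equation}
In the second formula, the sign of $\psi$ is corrected by multiplying the isomorphisms $F_i/F_{i-1}\simeq\Omega^{n-i}$ by $(-1)^i$.

\subsection{New sheaves}
For $y\in\Sigma$, restrict $\src$ and $\tgt$ to elementary modifications at $y$, and put
\[
h_y=\tgt_!\src^*,\qquad h_y^L=\src_!\tgt^* .
\]
On $B_n^\Sigma$, the map $\tgt$ is proper and $\src$ is a $\mathbb P^{n-1}$-bundle. So $h_y^L[2n-2]$ is left adjoint to $h_y$. The functor $h_y[n-1]$ is the Hecke functor of the standard representation.

We say that a sheaf $F$ on $B_n^\Sigma\times S$ is \emph{new at $y$} if $h_y^LF=0$. Equivalently, $\RHom(F,h_yF')=0$ for every sheaf $F'$.

\begin{lem}\label{newlem}
Let $n\ge1$, and let $F$ be new at every $y\in\Sigma$. Then $F\simeq I_nW_nF$, and $W_nF$ is new at every $y\in\Sigma$.
\end{lem}
\begin{proof}
The map $i_y\colon(E,v)\mapsto(E(y),v)$ is a closed embedding with image $\{v(y)=0\}$. The functor $i_{y*}$ is the Hecke functor of the determinant representation, so a shift of it is a direct summand of $h_y^n$. Hence $\RHom(F,i_{y*}F')=0$ for all $F'$, that is, $i_y^*F=0$.

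This holds for all $y\in\Sigma$. So the stalks of $F$ vanish outside $B_n^{\Sigma,\circ}\times S$, and $F=j_!j^*F=I_nW_nF$. Since $\Phi$ and $j^*$ are linear, for any $F'$ we have
\[
\RHom(W_nF,h_yF')=\RHom(j^*F,j^*h_yj_*\Phi F')=\RHom(F,h_yj_*\Phi F')=0.\qedhere
\]
\end{proof}

\begin{prop}\label{new}
Let $F$ be a sheaf on $B_N\times S$.
\begin{enumerate}
\item[(a)] If $F$ is new at $x$, it vanishes on $B_N^d\times S$ for $d<0$.
\item[(b)] If $F$ is new at every point of $C$, then $F\simeq\Vac_N\boxtimes(W_1\cdots W_NF)$.
\end{enumerate}
\end{prop}
\begin{proof}
For (b), apply Lemma \ref{newlem} with $\Sigma=C$ and $n=N,N-1,\dots,1$.

For (a), extend $F$ by zero to $B_N^{\{x\}}\times S$. A modification at $x$ does not change the torsion, so the extension is still new at $x$. By Lemma \ref{newlem}, it has the form $I_N\cdots I_1F_0$, with $F_0$ a sheaf on $B_0^{\{x\}}\times S$. The functors $I_n$ preserve $d$, and there are no torsion sheaves of negative length.
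\end{proof}

\subsection{Hecke translates of the period}\label{Xx}
Let $\cX_x$ be the ind-stack of $((E_1,v),E_2)\in B_N\times\Bun_N$ together with an isomorphism $E_1\simeq E_2$ over $C\smallsetminus x$. The projection $f_x\colon\cX_x\to B_N\times\Bun_N$ is ind-affine. It is covariant and contravariant for modifications at $x$ in either variable.

For a representation $U$ of $\GL_M\times\GL_N$, let $\Hk_U$ be its Hecke functor at $x$.

\begin{prop}\label{bound}
For every $U$ and $d$, we have $\Hk_UP^d\in D^{\ge0}(\Bun_G)$.
\end{prop}
\begin{proof}
We first show that for all $a,b\ge0$,
\begin{equation}\label{est}
(h_x^a\boxtimes h_x^b)\cK^d\in D^{\ge d+(a+b)(N-1)} .
\end{equation}
We use the nearby cycles argument of \cite{G1}.

By Riemann--Roch, $B_N^d$ is locally cut out by some number $r$ of equations in a smooth stack of dimension $d+r$. So $k_{B_N^d}\in D^{\ge d}$.

Let $\cX'\to C$ be defined like $\cX_x$, with an isomorphism over $C\smallsetminus\{x,y\}$ for a variable point $y\in C$. Let $Y$ classify a point $y$, a pair $(E,v)\in B_N^d$, and two chains of elementary modifications of $E$. The first has length $a$, takes place at $y$ and ends with $E_1$. The second has length $b$, takes place at $x$ and ends with $E_2$. The map $\rho\colon Y\to\cX'$ is proper, and $Y$ is smooth over $B_N^d\times C$. So $\rho_*k_Y$ is locally acyclic over $C$.

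For $y\ne x$, the bundle $E$ can be recovered from $E_1$ and $E_2$. There $\rho_*k_Y[(a+b)(N-1)]$ is the direct image, under a closed embedding, of a twisted product of $k_{B_N^d\times(C\smallsetminus x)}$ with two Satake sheaves. So it lies in $D^{\ge d+1}$. By local acyclicity, its fibre at $y=x$ is computed by nearby cycles, and so lies in $D^{\ge d}$. Applying the left $t$-exact functor $f_{x!}$ gives \eqref{est}.

The sheaf in \eqref{est} lives on the component $|E_1|=d+a$. By Lemma \ref{fourier} and the affineness of $p_M$, the functor $\bW$ lowers the bound on this component by at most $(N-M)(d+a)-\kappa$. As $\bW$ is linear, \eqref{WK} gives
\[
(h_x^a\boxtimes h_x^b)P^d\in D^{\ge a(M-1)+b(N-1)} .
\]
This is the claim for $U=V^{\otimes a}\boxtimes V^{\otimes b}$. Every irreducible representation is a summand of such a $U$ twisted by powers of the two determinants. The determinants act by automorphisms of $\Bun_G$.
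\end{proof}

\section{Compatibility of actions}\label{comp}

\subsection{Comodules}
Let $\cA_j$ be the category of $S_j$-equivariant sheaves on $C^j$. The sum $\cA=\bigoplus_{j\ge0}\cA_j$ is symmetric monoidal under induction of exterior products.

Let $\widetilde\cT_j$ be the stack of torsion sheaves of length $j$ with a complete flag. It is smooth over $C^j$. The map
\[
\widetilde\cT_j\times_{C^j}\widetilde\cT_j\to C^j\times\cT\times\cT
\]
is proper, small and birational onto its image. So the direct image $\mathrm{Spr}_j$ of the constant sheaf is a shifted intermediate extension from the locus of distinct points \cite{Lau}. It is therefore $S_j$-equivariant and multiplicative for the Hall product. Perverse sheaves have no negative Ext groups, so these structures are automatically coherent. We obtain a monoidal functor
\[
\cA\to\Shv(\cT\times\cT),\qquad \cF\mapsto\bigl(\mathrm{pr}_!(\cF\otimes\mathrm{Spr}_j)\bigr)^{S_j}[2j(N-1)]\quad(\cF\in\cA_j).
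\]
We denote the product of $\cA$ and the resulting actions by $\star$.

The pullback of $\mathrm{Spr}_j[j(M+N-2)]$ to the Hecke stack of $\Bun_G$ is the Satake sheaf of $(V\boxtimes V)^{\boxtimes j}$, with its usual action of $S_j$. Both are intermediate extensions, and they agree over distinct points. So by Theorem \ref{glc}, the action of $\cA$ on $\Shv(\Bun_G)$ is given by
\begin{equation}\label{spec}
\cF\star K\simeq R\Gamma_{\mathrm{dR}}\bigl(C^j,\cF\otimes(\sigma_M\otimes\sigma_N)^{\boxtimes j}\bigr)^{S_j}\otimes K[j(N-M)].
\end{equation}
In particular, up to this shift, $k_C$ and $k_x\in\cA_1$ act as $H$ and $H_x$.

For $\cF\in\cA_1$, the objects $\Sym^j\cF=(\cF^{\star j})^{S_j}$ form a graded cocommutative coalgebra. A \emph{comodule} over it is a family $(K^d)_{d\in\mathbb Z}$ with coherently coassociative maps $K^d\to\Sym^j\cF\star K^{d-j}$. An oplax linear functor takes comodules to comodules.

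Let $\Prim_\cF(K)$ be the cobar construction of $K$, regarded as a pro-object. In the opposite category, $K$ is a module over a free commutative algebra, and $\Prim_\cF(K)$ is its tensor product with the trivial module. This gives the following standard properties.
\begin{enumerate}
\item[(P1)] $\Prim_\cF(K)^d$ is a tower with layers $\Lambda^j\cF\star K^{d-j}[-j]$, $j\ge0$. It is an honest object if finitely many layers are nonzero. Its formation commutes with linear functors.
\item[(P2)] A fibre sequence $\cF'\to\cF\to\cF''$ gives $\Prim_\cF\simeq\Prim_{\cF'}\circ\Prim_{\cF''}$.
\item[(P3)] Suppose that $\cA$ acts by \eqref{spec} with the shift removed. As $H$ and $H_x$ are dualizable, comodules for $k_C$ and $k_x$ are the same as modules over $R$ and $R_x$. The limits of $\Prim_{k_C}$ and $\Prim_{k_x}$ are the functors $\Prim$ and $\Prim_x$ of \S\ref{coh}.
\end{enumerate}

\subsection{Coaction on the diagonal kernel}
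We construct the coaction on an auxiliary space, where the relevant mapping spaces are discrete.

Let $\cX$ be the prestack of $((E_1,v),E_2)\in B_N\times\Bun_N$ together with a generic isomorphism $E_1\simeq E_2$. In a family over $S$, this is the germ of an isomorphism over an open subset of $S\times C$ that is dense in every fibre. The category $\Shv(\cX)$ is defined by $!$-pullbacks, and every map of prestacks has a $!$-direct image, left adjoint to the $!$-pullback \cite[\S1]{G2}.

The projection $f\colon\cX\to B_N\times\Bun_N$ is covariant and contravariant in both variables. In particular, $\tgt$ is proper on each component and $(\src,\cok)$ is smooth. So the formula of \S\ref{hall} defines an action on $\Shv(\cX)$, and $f^!$ is linear. Hence $f_!$ is oplax linear.

Let $u\colon B_N\to\cX$ be the closed embedding of the locus $E_1=E_2$. Put $\Pi^d=u_*k_{B_N^d}$, so that $f_!\Pi^d=\cK^d$.

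\begin{lem}\label{discrete}
Let $\cF$ be $k_C$ or $k_x$. Then $\RHom(\Pi^d,\cF^{\star j}\star\Pi^{d-j})$ lies in degrees $\ge0$. For $\cF=k_C$, its degree zero part is spanned by a class $\tau_j$. These classes are $S_j$-invariant, and $\tau_{i+j}=(\mathrm{id}\star\tau_j)\circ\tau_i$.
\end{lem}
\begin{proof}
Let $T\subset C^j$ be the support of $\cF^{\boxtimes j}$. Let $Y$ classify a pair $(E,v)\in B_N^{d-j}$ and two chains of $j$ elementary modifications of $E$, taking place at the same sequence of points in $T$. Then $\cF^{\star j}\star\Pi^{d-j}$ is the direct image of $k_Y[2j(N-1)]$ under the proper map $Y\to\cX$ given by the two ends. Let $\mathrm{St}\subset Y$ be the closed substack where the ends coincide. By base change, the complex in question is
\[
R\Gamma_{\mathrm{St}}(Y,k)[2j(N-1)].
\]

Trivializing $E$ near the points of modification shows that the pair $(Y,\mathrm{St})$ is, smooth-locally, the product of $B_N^{d-j}$ with a pair of varieties $(Y_0,\mathrm{St}_0)$. The variety $Y_0$ is smooth of dimension $\dim T+2j(N-1)$. Convolution in the affine Grassmannian is semismall, so the fibres of $\mathrm{St}_0\to T$ have dimension at most $j(N-1)$. Thus $\mathrm{St}_0$ has codimension at least $j(N-1)$, and the first claim follows from purity.

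Let $T=C^j$. Over distinct points, the two chains coincide. So the only component of codimension $j(N-1)$ is the diagonal, which is smooth over $B_N^{d-j}$. It is connected, because scaling $v$ contracts $B_N^{d-j}$ to $\Bun_N^{d-j}$. Hence the degree zero part is spanned by the class $\tau_j$ of the diagonal.

A class of degree zero is determined by its restriction to the locus of distinct points. There $\tau_j$ is the product of $j$ copies of the class of the diagonal in $\mathbb P^{N-1}\times\mathbb P^{N-1}$. These classes are even, which gives the last two claims.
\end{proof}

\begin{cor}\label{coact}
The classes $\tau_j$ make $\Pi=(\Pi^d)$ a comodule for $k_C$. A comodule structure on $\Pi$ for $k_x$ is determined, up to isomorphism, by its components with $j=1$.
\end{cor}
\begin{proof}
The space of comodule structures is a limit of products of the spaces of maps
\[
\Pi^d\to\Sym^{j_1}\cF\star\cdots\star\Sym^{j_r}\cF\star\Pi^{d-j_1-\cdots-j_r}.
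\]
These are retracts of the mapping spaces of Lemma \ref{discrete}, so they are discrete. Hence a comodule structure is the same as one in the homotopy category. There the first claim is Lemma \ref{discrete}. The second follows from coassociativity, since $\Sym^j\cF\to\cF^{\star j}$ is split injective.
\end{proof}

Applying $f_!$, we see that $\cK=(\cK^d)$ is a comodule for $k_C$. It is a comodule for $k_x$ through the restriction map $k_C\to k_x$.

On $B_N\times\Bun_N$, the object $\Lambda^jk_x$ acts as the Hecke functor of $\Lambda^j\sV$, which is zero for $j>N^2$. So $\Prim_{k_x}(\cK)^d$ is a sheaf, by (P1).

\subsection{The local computation}
This is the only place where Theorem \ref{local} is used.

\begin{prop}\label{locnew}
The sheaves $\Prim_{k_x}(\cK)^d$ are new at $x$ in the first variable.
\end{prop}
\begin{proof}
Let $\cS^+\subset\cS$ consist of the objects supported on $\{v\in L_1\}$. It is stable under polynomial representations, and the formulas for $h_x$ and $h_x^L$ define endofunctors $h$ and $h^L$ of $\cS^+$. As before, a shift of $h^L$ is left adjoint to $h$.

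By Theorem \ref{local}(a), the internal endomorphism algebra of $\delta$ has no negative cohomology, and its $H^0$ is $\Sym(\sV^*)$. So $\Sym(\sV^*)$ acts on $\delta$. Equivalently, $\delta$ is a comodule for $k_x$. Put
\[
K_0=\iHom_{\Sym(\sV^*)}(k,\delta)\in\cS^+ .
\]
Since $\mathfrak A$ is free over $\Sym(\sV^*)$, for every representation $U$ we have
\[
\Ext^\bullet(K_0,U*\delta)=\bigl(U\otimes\Sym(\sV[-2])\bigr)^{\GL_N\times\GL_N}.
\]
This vanishes if the centre of the first $\GL_N$ acts on $U$ with positive weights.

By Theorem \ref{local}(b), the category $\cS^+$ is generated by the objects $(V_\alpha\boxtimes V_\beta)*\delta$ with $\alpha$ a partition. The functor $h$ replaces $V_\alpha$ by $V\otimes V_\alpha$, up to a shift. Hence $\RHom(K_0,hF)=0$ for all $F\in\cS^+$, and so $h^LK_0=0$.

Choose a formal coordinate at $x$. Restriction to the formal disc gives a map $r$ from $\cX_x$ to the stack of triples $(L_1,L_2,v)$ with $v\in L_1$. Both $r$ and $f_x$ are covariant and contravariant for modifications at $x$. So $f_{x!}r^*$ is linear for these modifications and, by base change, intertwines $h^L$ with $h_x^L$. It remains to show that $f_{x!}r^*\delta\simeq\cK$ as comodules for $k_x$.

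The space $\Ext^0(\delta,\sV*\delta)$ is one-dimensional, by Theorem \ref{local}(a). As in Lemma \ref{discrete}, the diagonal in $\mathbb P^{N-1}\times\mathbb P^{N-1}$ defines a nonzero class in it. After rescaling $\sV$, we may assume that this class is the component $j=1$ of the coaction on $\delta$.

Let $\iota\colon\cX_x\to\cX$ be the natural map. Like $f_!$, the functor $\iota_!$ is oplax linear for modifications at $x$. So $\iota_!r^*\delta=\Pi$ acquires a comodule structure for $k_x$, whose components with $j=1$ are the images of $\tau_1$ under $k_C\to k_x$. By Corollary \ref{coact}, it is the structure constructed there. Applying $f_!$ finishes the proof, since $f\iota=f_x$.
\end{proof}

\subsection{Primitives of the diagonal kernel}

\begin{prop}\label{prim}
The sheaf $\Prim_{k_x}(\cK)^d$ vanishes for $d<0$. The object $\Prim_{k_C}(\cK)$ is concentrated in weight $0$, where it equals $\Vac_N\boxtimes\Poinc_N[-\kappa_N]$.
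\end{prop}
\begin{proof}
The first claim follows from Propositions \ref{locnew} and \ref{new}(a).

Let $\cF'$ be the extension by zero of $k_{C\smallsetminus x}$. Apply (P2) to the sequence $\cF'\to k_C\to k_x$. By (P1), the object $\Prim_{k_C}(\cK)^d$ is a tower with layers
\[
\Lambda^j\cF'\star\Prim_{k_x}(\cK)^{d-j}[-j].
\]
By the first claim, these vanish for $j>d$. So $\Prim_{k_C}(\cK)^d$ is a sheaf.

The object $\cF'$ acts by modifications away from $x$, so its action commutes with $h_x^L$, by base change. As $\Lambda^j\cF'$ is a summand of $\cF'^{\star j}$, Proposition \ref{locnew} shows that every layer is new at $x$. So $\Prim_{k_C}(\cK)^d$ is new at $x$.

This sheaf does not depend on $x$, and $x$ was arbitrary. So it is new at every point of $C$. By Proposition \ref{new}(b) and the linearity of the functors $W_n$,
\[
\Prim_{k_C}(\cK)\simeq\Vac_N\boxtimes\Prim_{k_C}(W_1\cdots W_N\cK).
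\]
The point $B_0$ has no nontrivial modifications, so $\cA_j$ acts by zero on $\Shv(B_0\times\Bun_N)$ for $j>0$. The last factor is therefore $W_1\cdots W_N\cK$, which is given by \eqref{vac}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $Q^d=P^d[-d]$. By \eqref{WK},
\[
Q^d\simeq\bW\cK^d[\kappa-(N-M)d].
\]
The functor $\bW$ is linear, so $\bW\cK$ is a comodule for $k_C$. Shifting its component of weight $d$ by $[-(N-M)d]$ removes the shift in \eqref{spec}. So by (P3), $Q$ is an $R$-module in $D(\Bun_G)$. We claim that it has type $\Poinc_M\boxtimes\Poinc_N$.

Condition (ii) of Definition \ref{type} follows from Proposition \ref{prim} and (P1).

For (iii), note that $W_{M+1}\cdots W_N\Vac_N=\Vac_M$. By Proposition \ref{prim} and \eqref{vac}, $\Prim(Q)$ is concentrated in weight $0$, where it equals
\[
\Poinc_M[\kappa_M]\boxtimes\Poinc_N[-\kappa_N][\kappa]=\Poinc_M\boxtimes\Poinc_N .
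\]

For (i), take the minimal equivariant free resolution of the $n$-th power of the augmentation ideal of $\Sym((k^M\otimes k^N)^*)$. It has length at most $MN$, and its generators are representations $U$ of weights $-e$ with $e\ge n$. Such a generator contributes to $(\fm^n\otimes_{R_x}Q)^d$ the object
\[
\Hk_UQ^{d+e}=\Hk_UP^{d+e}[-d-e],
\]
shifted to the left by at most $MN$. By Proposition \ref{bound},
\[
(\fm^n\otimes_{R_x}Q)^d\in D^{\ge d+n-MN}(\Bun_G).
\]
The limit over $n$ lies in $D^{\ge m}$ for every $m$, so it is zero. By Lemma \ref{complete}, $Q$ is complete. This proves the claim.

By Theorem \ref{glc}, $\LL(Q)$ is an $R$-module of type $\omega_{\Loc}$ in $\IndCoh_\Nilp(\Loc)$. So is $\Psi(L)$, by Proposition \ref{Ltype}. Proposition \ref{recog} now gives $\LL(P^d)[-d]\simeq\Psi(L^d)$ for every $d$.
\end{proof}

\begin{rem}
The construction of the isomorphism uses the point $x$. We have not studied its dependence on this choice. We also make no claim about the Betti and $\ell$-adic forms of the conjecture.
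\end{rem}

\end{document}
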